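\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\ord}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Resurgence of eigenvalues and resonances]{Resurgence and exact multi-instanton expansions\\ for eigenvalues and predissociation resonances}
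\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ coupled one dimensional semiclassical Schr\"odinger equations with polynomial coefficients. We prove that the Rayleigh--Schr\"odinger series at the bottom of a well is resurgent. We then express the eigenvalues and resonances, without remainder, by convergent series $\sum_p e^{-p/h}a_p$, where the $p$'s are action integrals and the $a_p$'s are Borel sums of resurgent functions. This holds at the bottom of a well, at excited energies, and at an energy-level crossing, with no assumption on the complex turning points. For $N=1$ it gives the convergence and the exactness of the multi-instanton expansions predicted by Zinn-Justin.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about exact formulas for the eigenvalues and resonances of semiclassical Schr\"odinger systems in one dimension. Such systems come from the Born--Oppenheimer description of a diatomic molecule. Each equation, or channel, corresponds to an electronic level, and $h^2$ is the inverse of the nuclear mass. When a bonding level interacts with an anti-bonding one, the vibrational states become predissociation resonances, whose imaginary parts give the decay rates.

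What is known about them is asymptotic. Below the crossing of the two levels the widths are exponentially small \cite{Kl,GrMa,MaSo}. At the crossing energy, Fujii\'e, Martinez and Watanabe \cite{FMW1} found widths of order $h^{5/3}$. Higher energies and degenerate crossings are treated in \cite{FMW2,AFH}.

For a single equation much more is expected. The perturbation series of an eigenvalue usually diverges \cite{BeWu}. For the anharmonic oscillator its Borel sum is the eigenvalue \cite{GGS}, but this fails in the presence of tunnelling. Zinn-Justin conjectured that the eigenvalue is then the sum of infinitely many Borel-summed terms with exponentially small weights (see \cite{ZJ}). Following Voros \cite{Vo}, Delabaere, Dillinger and Pham \cite{DDP} derived such expansions from the statement that WKB series are resurgent in the sense of \'Ecalle \cite{Ec}, that is, that their Borel transforms continue endlessly. We refer to \cite{Ni} for the status of that statement. It is proved there when the turning points are simple, which excludes the bottom of a well.

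For systems there is a further obstacle, pointed out in \cite{FMW1}. With four phase functions, the paths on which the exact WKB method rests need not exist. New Stokes curves appear \cite{BNR}, and they generate networks that may be infinite \cite{GMN}. The closest results here are those of Simpson \cite{Si}, who continues the Laplace transform of the monodromy of a generic connection, and of Nemes \cite{Ne}, who sums WKB solutions of higher order equations in suitable domains. They do not treat eigenvalues.

Here we obtain the exact expansions for any number of channels with polynomial potentials. The Rayleigh--Schr\"odinger series are resurgent (Theorem \ref{thRS}). Near every energy, the quantization condition is a convergent series of resurgent terms (Theorem \ref{thQ}). Under an assumption on the real turning points only, so are the resonances themselves (Theorem \ref{thmain}). This includes the crossing considered in \cite{FMW1}. To our knowledge, Theorems \ref{thRS} and \ref{thmain} had no complete proof for general polynomial potentials, even when $N=1$.

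We do not use Stokes curves. We triangulate the complex plane and take a local WKB basis on each triangle, for $h$ in a narrow sector. We then normalize these bases so that the matrices relating them are determined by finitely many functions of $h$. When $h$ moves to the next sector, these functions change by a convergent series in themselves and in small exponentials. Resurgence and summability both follow from this closed system.

Several ideas are borrowed. The normalization is a discrete analogue, in the spirit of \cite{Fo}, of spectral networks \cite{GMN} and of the gauge fixing of \cite{CLM}. Near a turning point it is a version of the classical reduction to Stokes matrices \cite{Lo1}. Kontsevich and Soibelman \cite[Conjecture 4.2.1]{KoSo} proposed that nonlinear gluing of this kind should produce resurgent series, and Proposition \ref{propsum} is close to their factorization of analytic wall-crossing transformations.

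The results are stated in Section \ref{sect2}. The local bases are constructed in Section \ref{sect3} and normalized in Section \ref{sect4}. Section \ref{sect5} deals with resurgence and summation. The real turning points are studied in Section \ref{sect6}, the quantization condition is written in Section \ref{sect7}, and it is solved in Section \ref{sect8}. An appendix justifies our notion of Borel sum.

\section{Assumptions and results}\label{sect2}

For $N\ge1$ we consider the $N\times N$ system $Pu=Eu$, where
$$
P=h^2D_x^2+\operatorname{diag}(V_1,\dots,V_N)+hW,\qquad W=r_0(x)+r_1(x)hD_x+hr_2(x).
$$

{\bf Assumption (A1)} The $V_j$'s are non-constant real polynomials with pairwise distinct leading terms.

{\bf Assumption (A2)} $r_0,r_1,r_2$ are polynomial matrices with zero diagonal and, as $x\to\infty$,
$$
|r_0^{jk}|+|r_2^{jk}|+|r_1^{jk}||V_k|^{1/2}=\ord\big(|V_jV_k|^{1/4}\min_l|V_l|^{1/2}\big).
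$$

Constant interactions $W=r_0$ are allowed, and for $N=1$ any non-constant real polynomial is allowed. We call $E$ a resonance if $Pu=Eu$ has a non-zero solution that is square integrable on $e^{i\vartheta}\R$ for small $\vartheta>0$. This includes the eigenvalues of confining systems. Resonances are counted with their multiplicity as zeros of the corresponding Wronskian.

We fix an energy $E_0$. The set $T\subset\C$ of {\it turning points} consists of the zeros of the $V_j-E_0$ and of the $V_j-V_k$, $j\ne k$. We denote by $\Lambda\subset\C$ the group generated by the integrals
$$
\int_a^{a'}\sqrt{V_j(x)-E_0}\,dx\qquad(a,a'\in T),
$$
for all $j$ and all paths. It is finitely generated. We also fix $\theta\in(-\frac\pi2,\frac\pi2)$ such that $\Lambda\cap e^{i\theta}\R=\{0\}$. This excludes countably many directions.

Set $\eta=1/h$. Let $F(\eta)$ be holomorphic and $\ord(\exp|\eta|^\gamma)$ on
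$$
\Omega_\theta=\{\eta\,;\ |\eta|\ge R,\ \re(e^{i\theta}\eta)\ge|\eta|^\gamma\}
$$
for some $R>0$ and $\gamma\in(0,1)$. By turning the path of integration, the function
\begin{equation}\label{major}
b_F(t)=\int_{\eta_0}^{+\infty}e^{\eta t}F(\eta)\frac{d\eta}\eta\qquad(\re t<0,\ \eta_0\gg1)
\end{equation}
extends to $\C\setminus e^{i\theta}[0,\infty)$. We write $F\in\cR_\theta$, and call $F$ a {\it resurgent Borel sum}, if the following two conditions hold.
\begin{itemize}
\item $b_F$ continues across the open ray $e^{i\theta}(0,\infty)$ from both sides. Its jump, divided by $2\pi i$, is the Borel transform $\cB F$.
\item For each $L$ there is a finite subset of $\Lambda$ such that $\cB F$ continues along every polygonal path of length less than $L$ that starts on the ray near $0$ and avoids this subset.
\end{itemize}
Such an $F$ is determined by its values for $\eta>0$ modulo $\ord(e^{-c\eta})$. Suppose that $F$ has a Gevrey-1 expansion $\sum f_kh^k$. Then $\cB F=\sum f_kt^k/k!$, and $F=\eta\int_0^{e^{i\theta}\infty}e^{-\eta t}\cB F\,dt$ whenever this integral converges absolutely for large $\eta$ (see Lemma \ref{lemapp}).

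Let $V_j(x)=E_0+\omega^2(x-x_0)^2+\cdots$ have a non-degenerate minimum at $x_0\in\R$, with $\omega>0$, and suppose that $V_k(x_0)\ne E_0$ for $k\ne j$. We call $x_0$ a {\it well}. Let $S\sim\omega(x-x_0)^2/2$ solve $S'^2=V_j-E_0$. For each integer $n\ge0$, the transport equations determine a unique formal series
$$
e(h)=(2n+1)\omega+e_1h+e_2h^2+\cdots
$$
such that $Pu=(E_0+he(h))u$ has a non-zero formal solution $e^{-S/h}\sum_ka_k(x)h^k$ with the $a_k$'s holomorphic at $x_0$ (see \cite{HeSj,Kl}). This is the Rayleigh--Schr\"odinger series.

\begin{theorem}\label{thRS}
Under (A1)--(A2), the series $e(h)$ is the Gevrey-1 expansion of a unique element of $\cR_\theta$. In particular its Borel transform continues endlessly, with singularities in $\Lambda$.
\end{theorem}

We call a set $\Pi\subset\Lambda\cap\{\re p\ge0\}$ {\it discrete} if $\Pi\cap\{\re p\le M\}$ is finite for every $M$.

\begin{theorem}\label{thQ}
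Assume (A1)--(A2), and let $E_0\in\C$, $\sigma\in(0,1]$ and $C_0>0$. For $h>0$ small enough, the resonances $E=E_0+h^\sigma\rho$ with $|\rho|<C_0$ are given by the zeros of
\begin{equation}\label{quant}
\W(\rho,\eta)=\sum_{p\in\Pi}e^{-\eta p}F_p(\rho,\eta).
\end{equation}
Here $\Pi$ is discrete, $F_p(\rho,\cdot)\in\cR_\theta$ is holomorphic in $\rho$, and for some $K>0$ and $\beta<1$,
\begin{equation}\label{conv}
\sum_{p\in\Pi}|F_p(\rho,\eta)|\,e^{-K\eta^\beta(1+\re p)}\le1 .
\end{equation}
\end{theorem}

In order to solve this condition we add the following assumption.

{\bf Assumption (A3)} $E_0$ is real, and each real zero of each $V_j-E_0$ is either simple or a well.

Several channels may have a simple zero at the same point, and the potentials may cross to any order. Let $I$ run over the bounded components of the sets $\{x\in\R\,;\,V_j(x)<E_0\}$, and let $\cA_I(E)=\int\sqrt{E-V_j}\,dx$ be the action between the two corresponding turning points. The oscillating phases are recorded on the torus $\T$ of unitary characters of the group $\{b\in\R\,;\,ib\in\Lambda\}$, by the point $\chi_h(b)=e^{ib/h}$. If $\Lambda\cap i\R=\{0\}$, then $\T$ is a single point. We set
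$$
\cD(\rho,\chi)=\prod_{\rm wells}\frac1{\Gamma\left(\frac12-\frac\rho{2\omega}\right)}\ \prod_I\left(1+\chi(2\cA_I(E_0))\,e^{2i\rho\cA_I'(E_0)}\right).
$$
Its zeros are the harmonic and Bohr--Sommerfeld approximations. Our main result is the following.

\begin{theorem}\label{thmain}
Assume (A1)--(A3). Let $\cC\subset\C$ be a circle and $\T_0\subset\T$ a compact set such that $\cD\ne0$ on $\cC\times\T_0$. There are a discrete set $\Pi\subset\{0\}\cup\{\re p>0\}$ and functions $a_{l,p}(\chi,\cdot)\in\cR_\theta$ ($l\ge1$, $p\in\Pi$), continuous in $\chi\in\T_0$, with the following properties.

For $h$ small enough with $\chi_h\in\T_0$, the resonances $E_0+h\rho_j$ with $\rho_j$ inside $\cC$ are as many as the zeros of $\cD(\cdot,\chi_h)$ inside $\cC$, and
\begin{equation}\label{trans}
\sum_j\rho_j^l=\sum_{p\in\Pi}e^{-p/h}\,a_{l,p}(\chi_h,1/h).
\end{equation}
The series converges absolutely. More precisely, $\sum_{p\ne0}|a_{l,p}|e^{-Kh^{-\beta}\re p}\le1$ for some $K=K(l)$ and $\beta<1$. In particular, if $\cC$ encloses a single simple zero, the resonance is exactly
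$$
E(h)=E_0+h\sum_{p\in\Pi}e^{-p/h}a_{1,p}(\chi_h,1/h).
$$
If this zero is the number $(2n+1)\omega$ attached to a well, then $a_{1,0}$ is the Borel sum of $e(h)$ given by Theorem \ref{thRS}.
\end{theorem}

\begin{remark}\sl
Since $\T$ is compact, finitely many choices of $(\cC,\T_0)$ describe all the resonances in $|E-E_0|\le C_0h$. The example $V_1=x^2+x$, $V_2=-x$, $E_0=0$, with a constant interaction, has the crossing geometry of \cite{FMW1}, and all the zeros of $\cD$ are simple. Theorem \ref{thQ} with $\sigma=2/3$ covers an energy window of the size studied there.
\end{remark}

\begin{remark}\label{remclass}\sl
If $\Lambda\subset\R$, our sums are ordinary lateral Borel sums. This is the case at $E_0=0$ for $x^2+x^4$, $x^2-x^3$ and $(x^2-1)^2$. If $N=1$, $V$ is even and $V(0)>E_0$, the even and odd states can be treated separately, so that each eigenvalue of a double well has its own expansion. Both facts are proved in Section \ref{sectrem}.
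\end{remark}

\begin{remark}\sl
For general $\Lambda$ we do not prove exponential bounds on $\cB F$ along the ray. This is why the sums are defined through $b_F$. Nor do we compute the expansions of the terms $p\ne0$ in powers of $h$ and $\log h$, which are also part of the predictions in \cite{ZJ}.
\end{remark}

\section{Fundamental solutions}\label{sect3}

With $E=E_0+h^\sigma\rho$ and $Y=(u,hu')$, the system reads
\begin{equation}\label{sys}
Y'=(\eta A(x)+B(x,\eta,\rho))Y,
\end{equation}
where $B=\ord(|\eta|^{1-\sigma})$ locally. We let $\eta$ be large on the Riemann surface of the logarithm. Everything below is holomorphic in $\rho$, and uniform for $\rho$ in a fixed large disc.

The eigenvalues $\xi_1,\dots,\xi_{2N}$ of $A$ are the $\pm\sqrt{V_j-E_0}$. Their indices, called {\it sheets}, are continued along whichever path is considered. Let $Z=\operatorname{diag}(Z_i)$ with $Z_i'=\xi_i$. For a {\it pair} $\alpha=(i,j)$, $i\ne j$, we write $Z_\alpha=Z_i-Z_j$, and similarly for other functions of a sheet.

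A {\it frame} is an invertible matrix $G$ such that $Ge^{\eta Z}$ solves (\ref{sys}). The quotient $J=G^{-1}\widetilde G$ of two frames is {\it flat}: its diagonal is constant, and the entry $J_\alpha$ is a constant multiple of $e^{\eta Z_\alpha}$. In particular $J$ has a value at a turning point on the boundary of its domain.

A function of $\eta$ is {\it small} if it is $\ord(e^{-c|\eta|})$ for some $c>0$. It is {\it moderate} if it is $\ord(\exp C|\eta|^\beta)$ for some $C$, where $\beta<1$ is fixed in the next proof.

\subsection{Local frames}
Along a ray $\arg x={\rm const}$, the quotient $Z_\alpha/|Z_\alpha|$ has a limit at infinity, which we call the {\it vector} of the ray. Given a direction $\phi$, the ray {\it descends} for $\alpha$ if $e^{i\phi}$ times this vector has negative real part. Set $X_r=\{|x|\le1/r,\ \operatorname{dist}(x,T)\ge r\}$.

\begin{proposition}\label{propframes}
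For $r$ small enough there is $\ell>0$ with the following property. Let $U$ be a disc of radius $\ell$ centred in $X_r$, or an open sector of angle $\ell$ in $\{0<|x-a|<2r\}$, $a\in T$, or in $\{|x|>1/2r\}$. For every $\phi$, there is a frame on $U$, holomorphic in $\eta$ for $\arg\eta$ near $\phi$, which is moderate together with its inverse on compact subsets of $U$. If $\sigma=1$, it has an invertible limit there as $\eta\to\infty$. The quotient $J$ of two such frames has the following properties.
\begin{enumerate}
\item Its off-diagonal entries are small at each point of the overlap.
\item For overlapping sectors at $a$, the matrix $J(a)$ is moderate.
\item For sectors at infinity, $J_\alpha=0$ unless all the rays of the overlap descend for $\alpha$ in the direction $\arg\eta$. If the two sectors coincide, $J_{ii}=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the coordinate $w=x$, $\log(x-a)$ or $\log x$, and denote $d/dw$ by a dot. In the eigenbasis of $A$ formed by the vectors $(V_j-E_0)^{-1/4}(1,\pm\sqrt{V_j-E_0})$, the matrix of the system is $\eta\dot Z+R$. Let $\mu=\min_\alpha|\dot Z_\alpha|$.

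By (A1)--(A2), $R=\ord(|\eta|^{1-\sigma}\mu)$ near $X_r$ and near infinity, and $\mu\ge c|x|$ near infinity. Near $a$ we have $R=\ord(|\eta|^{1-\sigma}|x-a|^{-C})$ and $\mu\ge|x-a|^C$. There we work on $|x-a|\gtrsim|\eta|^{-\kappa}$, with $\kappa>0$ small. In all cases, $\eta\dot Z+R$ is then diagonalized by a holomorphic matrix $I+\ord(|\eta|^{-\sigma/2})$. By Cauchy's inequalities this change of basis leaves a remainder $\ord(|\eta|^{-\sigma/2})$. After a second diagonalization we obtain a basis $Q$ in which the matrix of the system is $\dot\Phi+R_2$, with $\Phi$ diagonal and
$$
\dot\Phi-\eta\dot Z=\ord(|\eta|^{1-\sigma/2}\mu),\qquad R_2=\ord(|\eta|^{-1}\mu^{-1}).
$$
We require $\Phi=\eta Z$ at a fixed point of $U$. Neither $Q$ nor $\Phi$ depends on $\phi$.

The arguments of the $\dot Z_\alpha$ are almost constant on small discs. They are also almost constant on thin horizontal half-strips, where $\dot Z_\alpha\sim c_\alpha e^{m_\alpha w}$ with $m_\alpha>0$. Hence we can enclose $U$ in a parallelogram, or in a half-strip with an oblique end, with the following property. Each $\re(e^{i\phi}Z_\alpha)$ has a derivative of modulus at least $c|\dot Z_\alpha|$ along two opposite sides, and along all the cross segments parallel to a third side. Indeed, we only have to stay away from finitely many slopes and, for horizontal sides, from finitely many values of $\im w$. Near $a$, we cut the half-strip by the translate of its end by $-\kappa\log(e^{-i\phi}\eta)$, so that the corners are holomorphic in $\eta$.

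The same monotonicity holds for $\re\Phi_\alpha$ when $\arg\eta$ is near $\phi$. So every point is reached from the highest corner $w_\alpha$, possibly at infinity, by two segments along which $\re\Phi_\alpha$ decreases. Let $w_{ii}$ be a fixed corner, at infinity if there is one. The integral of $|R_2|$ along these paths tends to $0$ as $\eta\to\infty$. Therefore the equation
\begin{equation}\label{lev}
g_{ij}(w)=\delta_{ij}+\int_{w_{ij}}^we^{\Phi_{ij}(w)-\Phi_{ij}(w')}(R_2g)_{ij}(w')\,dw',\qquad\Phi_{ij}=\Phi_i-\Phi_j,
\end{equation}
has a solution $g=I+o(1)$, obtained by iteration. Moreover $g\to I$ as $x\to\infty$. We set $G=Qge^{\Phi-\eta Z}$.

This frame and its inverse are moderate on bounded parts of the domain if $\beta\ge1-\sigma/2$, and $G$ converges on compact subsets if $\sigma=1$. Moving a flat matrix from $|x-a|\sim|\eta|^{-\kappa}$ to $a$ costs a factor $\exp\ord(|\eta|^{1-\kappa})$. This gives (2), with $\beta=\max(1-\sigma/2,1-\kappa)$.

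For (1), $J_\alpha$ is moderate on a neighbourhood of the point, and $\re(\eta Z_\alpha)$ is larger by $c|\eta|$ somewhere in this neighbourhood. For (3), $(g^{-1}\widetilde g)_{ij}$ is a constant multiple of $e^{\Phi_{ij}}$ and tends to $\delta_{ij}$. If some ray does not descend for $\alpha$, then $\re\Phi_\alpha\to+\infty$ on a nearby ray, so the constant is zero.
\end{proof}

\subsection{The triangulation}
We take a smooth triangulation of $X_r$ in which $X_r\cap\R$ is a union of edges, and subdivide each triangle into $n^2$ triangles in the standard way. We join the vertices on $|x-a|=r$ to $a$ by segments, and those on $|x|=1/r$ to infinity by rays. This divides $\C$ into finitely many triangles, some of them unbounded. The vertices that are not turning points are called {\it regular}. Infinity is not a vertex.

The {\it vector} of an edge $[v,v']$ at $v$, for the pair $\alpha$, is $Z_\alpha(v')-Z_\alpha(v)$. Near $a\in T$ we set
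$$
z_i=Z_i(a)-Z_i,\qquad\widetilde z_i(x)=\int_a^xz_i(x')\frac{dx'}{x'-a}.
$$
Then $z_\alpha\sim c(x-a)^m$ and $\widetilde z_\alpha\sim z_\alpha/m$ for some $m>0$. The $Z_\alpha$'s are conformal off $T$. Hence, taking $r$ small and then $n$ large, we have the following.

(T1) At a regular vertex, for each $\alpha$, the vectors of the successive edges turn once around $0$, by angles in $(0,\pi)$. In an unbounded triangle, the vector of each ray lies strictly between the two vectors at the vertex of the other ray.

(T2) On $|x-a|=r$, the arguments of $z_\alpha$ and $\widetilde z_\alpha$ are increasing, differ by less than $\pi/8$, and vary by less than $\pi/8$ between adjacent vertices.

(T3) Each closed triangle $\Delta$, deprived of $T$, lies in one of the sets $U$ of Proposition \ref{propframes}. We fix such a set and denote its frame by $G_\Delta$.

\section{Normalized solutions}\label{sect4}

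\subsection{Marked edges}
We fix a direction $\phi$, and call $\re(e^{i\phi}Z_\alpha)$ the {\it height} for $\alpha$. An edge $[v,v']$ {\it descends} from $v$ if $v'$ is strictly lower than $v$. It descends {\it weakly} if $v'$ is not higher.

At each regular vertex, and for each $\alpha$, we {\it mark} one descending edge or ray. This is possible by (T1). At a turning point $a$, let $x_k$ be the successive neighbours of $a$, counterclockwise, and let $y_i=\im(e^{i\phi}\widetilde z_i)$. We mark $[a,x_{k+1}]$ for $\alpha$ when
\begin{equation}\label{mark}
y_\alpha(x_k)<0\le y_\alpha(x_{k+1}).
\end{equation}
The angular derivative of $y_\alpha$ is $\re(e^{i\phi}z_\alpha)$. So (T2) gives two properties.

(M1) The edges marked at $a$ descend from $a$. Each maximal run of consecutive edges descending from $a$ for $\alpha$, strictly or weakly, contains exactly one edge marked for $\alpha$.

(M2) If $[a,x_k]$ and $[a,x_{k+1}]$ both descend weakly for $\alpha$, then $y_\alpha(x_k)<y_\alpha(x_{k+1})$.

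If we keep the marks and the $y_i$'s and change $\phi$ slightly, then all marked edges still descend, and (M1)--(M2) still hold. Nothing else is used below, so a marking can be used in all nearby directions.

\begin{lemma}\label{lemrigid}
Consider matrices over a commutative ring. Let $J_k,J_k'$ be attached to the edges $[a,x_k]$. Suppose that their diagonal entries are invertible, and that their off-diagonal entries vanish unless they are marked at $a$. Let $K_k$ be attached to the triangles $(a,x_k,x_{k+1})$, with $(K_k)_\alpha=0$ unless both edges at $a$ descend weakly for $\alpha$. If $K_{k+1}=J_{k+1}^{-1}K_kJ'_{k+1}$ for all $k$, then all the $K_k$'s are diagonal.
\end{lemma}

\begin{proof}
Condition (\ref{mark}) is stable under composition of pairs. So it also holds for the non-zero off-diagonal entries of $J_{k+1}^{-1}$.

Let $\nu_k$ be the minimum of $0$ and of the $y_\alpha(x_k)$ with $(K_k)_\alpha\ne0$. The second inequality in (\ref{mark}) and (M2) give $\nu_{k+1}\ge\nu_k$, with strict inequality if $\nu_k<0$. Since $\nu_k$ is periodic, it vanishes.

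Suppose that some $(K_k)_\alpha$ is non-zero, and choose it so that $y_\alpha(x_k)\ge0$ is maximal. By the first inequality in (\ref{mark}), no other entry of $K_k$ contributes to $(K_{k+1})_\alpha$. Hence $(K_{k+1})_\alpha\ne0$. But $y_\alpha(x_{k+1})>y_\alpha(x_k)$ by (M2), which is a contradiction.
\end{proof}

\subsection{Normal form}
Let $|\arg\eta-\phi|\le\e$. A quantity is {\it $\e$-bounded} if it is $\ord(e^{C\e|\eta|})$. The constant $C$, and the constant $c$ in ``small'', do not depend on $\e$, and $\e$ is chosen small in terms of them.

A family of flat matrices indexed by the edges, or by the triangles, is {\it admissible} if on each cell:
\begin{itemize}
\item the diagonal entries and their inverses are $\e$-bounded;
\item the off-diagonal entries are $\e$-bounded at the turning points and small at the regular vertices;
\item the entry $\alpha$ vanishes if one of the sides of the cell (or the cell itself) is a ray that does not descend for $\alpha$.
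\end{itemize}
Each edge $e$ separates two triangles $\Delta,\Delta'$. We order them once and for all, counterclockwise around the turning points. By Proposition \ref{propframes}, the family $J_e=G_\Delta^{-1}G_{\Delta'}$ is admissible. Replacing $G_\Delta$ by $G_\Delta K_\Delta$ changes it into
$$
(J\cdot K)_e=K_\Delta^{-1}J_eK_{\Delta'}.
$$
We call $J$ {\it normal} if its unmarked off-diagonal entries vanish. Its {\it data} $u=(\tau,s)$ are its diagonal entries $\tau$, and the values $s$ at the turning points of the entries marked there. Bounds on data always include $\tau^{-1}$, and polynomials in the data may contain $\tau^{-1}$.

\begin{proposition}\label{propnormal}
Let $\e$ be small enough and $\eta$ large.

(a) Given $\e$-bounded data, there is a unique normal admissible $J$ with these data such that the ordered product of the $J_e^{\pm1}$ around each regular vertex is diagonal.

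(b) Given an admissible $J$, there is an admissible $K$, unipotent on the unbounded triangles, such that $J\cdot K$ is normal and admissible. Any other admissible family that makes $J$ normal is of the form $Kd$ with $d$ diagonal. Up to small errors, $J\cdot K$ has the same diagonal as $J$, and its data $s$ at $a$ are fixed polynomials in the entries of the $J_e(a)$ and in the inverses of their diagonal entries.

Both constructions are holomorphic.
\end{proposition}

\begin{proof}
We use the following consequence of the contraction principle. Let $\mathcal E$ be holomorphic and $\e$-bounded on a ball of radius $e^{-C\e|\eta|}$. Suppose that $\mathcal E(0)$ is small and that $d\mathcal E(0)^{-1}$ is $\e$-bounded. Then $\mathcal E$ has a unique zero in a ball of radius $e^{-C'\e|\eta|}$, and this zero is small.

(a) For each regular vertex $v$ and each $\alpha$ there is one unknown, the value at $v$ of the entry marked there. There is also one equation, the vanishing of the entry $\alpha$ of the product at $v$. Marked edges descend, so an entry marked at another vertex enters this product with a small factor. Hence $\mathcal E(0)$ is small. Up to a small error, $d\mathcal E(0)$ is diagonal, with monomials in $\tau$ as entries up to sign.

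(b) {\it First step: the turning points.} Fix $a\in T$. Let $J^0_k$ be as $J_k$ in Lemma \ref{lemrigid}. Let $K_k^0$ be unipotent, with off-diagonal entries only at the pairs for which both edges descend strictly. Consider
$$
\Theta:(J^0,K^0)\mapsto\big(K^0_{k-1}J^0_k(K^0_k)^{-1}\big)_k .
$$
Its target is the set of families with invertible diagonal, and with off-diagonal entries only at strictly descending pairs.

A run of $l$ descending edges contains $l-1$ triangles and one marked edge. So the source and the target of $\Theta$ are the same variety $(\C^*)^{n_1}\times\C^{n_2}$. By Lemma \ref{lemrigid}, $\Theta$ is injective. An injective endomorphism of a complex variety is surjective \cite{Ax}, and a bijective morphism of smooth irreducible complex varieties is an isomorphism. Thus $\Theta^{-1}$ is polynomial.

If an edge does not descend from $a$ for $\alpha$, the corresponding entry of $J$ is small at $a$, because it is small at the other end. We delete these entries and apply $\Theta^{-1}$ to the $J_e(a)$. We extend the resulting $K^0$ to flat matrices, and set $K^0=I$ on the other triangles. Then $\widetilde J=J\cdot K^0$ is admissible, $\widetilde J(a)-J^0$ is small, and all the unmarked off-diagonal entries of $\widetilde J$ are small.

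{\it Second step: the correction.} We look for $K=K^0(I+\varkappa)$ with $\varkappa$ off-diagonal. The unknowns are the $\varkappa_{\Delta,\alpha}$. The equations say that the unmarked entries $(e,\alpha)$ of $\widetilde J\cdot(I+\varkappa)$ vanish. On unbounded cells we keep only the pairs for which the rays descend. The equations omitted in this way hold automatically, since descending pairs are stable under composition.

We attach each unknown and each equation to the highest vertex of its cell for $\alpha$, and evaluate it there. Ties are broken by a fixed ordering of the vertices, in which the turning points come first. Then $\mathcal E(0)$ is small, and $d\mathcal E(0)$ is given by $\widetilde J_e\varkappa_{\Delta'}-\varkappa_\Delta\widetilde J_e$.

Consider an equation attached to $v$. Up to a small error, we may replace $\widetilde J_e(v)$ by its diagonal if $v$ is regular, and by $J^0_e$ otherwise. The value $\varkappa_{\Delta,\alpha'}(v)$ is a small multiple of the corresponding unknown, unless $v$ is one of the highest vertices of $\Delta$ for $\alpha'$. In that case the unknown is attached to $v$ or to an earlier vertex. So, up to a small error, $d\mathcal E(0)$ is block triangular, with $\e$-bounded entries and one diagonal block for each vertex.

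Let $v$ be regular and fix $\alpha$. By (T1), the edges attached to $v$ form a proper interval of consecutive edges, which contains the marked one. The triangles attached to $v$ are those between these edges. Starting from the two ends of the interval, the equations determine the unknowns one after the other, and we only divide by entries $\tau$.

At a turning point the block is square, by (M1). It is injective for all $J^0$, by Lemma \ref{lemrigid} over the ring $\C[\delta]/(\delta^2)$. Its determinant is then a polynomial in the data without zeros, and so it is a constant times a monomial in $\tau$. Thus $d\mathcal E(0)^{-1}$ is $\e$-bounded, and we obtain a small solution $\varkappa$.

{\it Uniqueness.} Let $K'$ be admissible, with $J\cdot K'$ normal. After a diagonal change, its diagonal is $I$. At $a$, up to small errors, it provides a preimage by $\Theta$ of the same family as above. Since $\Theta^{-1}$ is polynomial, $K'-K^0$ is small at $a$. It is also small at the regular vertices. So $K'=K^0(I+\varkappa')d$ with $\varkappa'$ small and off-diagonal and $d$ diagonal, and then $\varkappa'=\varkappa$.
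\end{proof}

\subsection{Change of sector}
We apply (b) to the frames $G_\Delta$. For every $\phi$ this gives {\it normalized frames} on a sector around $\phi$, with moderate holomorphic data. By compactness of the circle, we obtain increasing directions $\phi_m$, $m\in\Z$, and normalized frames near each closed sector
$$
\Sigma_m=\{\phi_m\le\arg\eta\le\phi_{m+1}\}.
$$
The directions and the markings are periodic. For $\sigma=1$ we choose the frames periodic too. We arrange that $\phi_0<0<\phi_1$, and that the frames on $\Sigma_0$ are those made for $\phi=0$. Let $u^m(\eta)$ be the data on $\Sigma_m$.

The families $d=(d_\Delta)$ of invertible diagonal matrices form a torus, which acts on the data. A polynomial in the data is {\it invariant} if it is fixed by those $d$ that equal $I$ on the unbounded triangles.

\begin{proposition}\label{propchange}
After a polynomial change of the coordinates $s$ in each sector $m\ne0$, we have
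\begin{equation}\label{change}
u^m=d_m\cdot\big(u^{m-1}+\psi_m(u^{m-1},\eta)\big)\qquad(\arg\eta=\phi_m).
\end{equation}
Here $d_m^{\pm1}$ is moderate and equals $I$ on the unbounded triangles. Each component of $\psi_m$ is a series $\sum_kc_ku^ke^{-\eta p_k}$, whose monomials have the same torus weight as that component. For some $\e,c>0$,
\begin{equation}\label{majo}
\sum_k|c_k|\,|e^{-\eta p_k}|\,e^{\e|\eta||k|}\le e^{-c|\eta|}\qquad(\arg\eta=\phi_m,\ |\eta|\gg1).
\end{equation}
The same holds with $m$ and $m-1$ exchanged in (\ref{change}).

All these exponents lie in a semigroup $\Pi_m\subset\Lambda$, periodic in $m$. On $\Pi_m$ the function $w_m(q)=\re(e^{i\phi_m}q)$ is positive and has finite sublevel sets. The changes of coordinates are equivariant, and they act separately on the data of the edges at each turning point.
\end{proposition}

\begin{proof}
Both markings can be used in the direction $\phi_m$. Let $u$ satisfy $|\tau^{\pm1}|,|s|<e^{\e|\eta|}$. We apply (a) with the first marking, then (b) with the second one, and call $F(u,\eta)$ the resulting data. Then $F=F^0(u)+\ord(e^{-c|\eta|})$, where $F^0$ comes from $\Theta^{-1}$. The map $F^0$ is polynomial, equivariant, and fixes $\tau$. Its inverse is obtained by exchanging the two markings.

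The quotient of the two systems of normalized frames is admissible, by Proposition \ref{propframes}. It is unipotent on the unbounded triangles. So the uniqueness statements in Proposition \ref{propnormal} give $u^m=d_m\cdot F(u^{m-1},\eta)$.

Choose a point $x_\Delta\notin T$ in each triangle, and consider the solutions $G_\Delta e^{\eta(Z-Z(x_\Delta))}$. They are related by constant matrices. The entry of these matrices that corresponds to a datum $u_\nu$ is
$$
U_\nu=u_\nu\exp\Big(-\eta\int_{\gamma_\nu}\xi\,dx\Big).
$$
Here $\gamma_\nu$ goes from $x_\Delta$ to $x_{\Delta'}$. For $\tau$ it stays on one sheet. For $s$ it passes through the turning point, where it changes sheet.

In these constant matrices, the equations solved in Proposition \ref{propnormal} do not contain $\eta$, and they are equivariant. By uniqueness, in the variables $U$, the maps $F(\cdot,\eta)$ are therefore restrictions of a single holomorphic map. It is defined on a connected Reinhardt domain, and so it has a Laurent expansion. Each monomial has the weight of its component. This means that the difference of the corresponding chains of paths has no boundary over the points $x_\Delta$. Its integral $p_k$ is thus in $\Lambda$.

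Cauchy's inequalities for $F-F^0$ give (\ref{majo}), with smaller $\e$ and $c$. Letting $|\eta|\to\infty$, we get $w_m(p_k)\ge c+\e|k|$ whenever $c_k\ne0$. We let $\Pi_m$ be generated by these exponents, for both directions of crossing. Finally, we express all the data in the coordinates of $\Sigma_0$ by composing the maps $(F^0)^{\pm1}$. This replaces $F^0$ by the identity. It keeps the exponents in $\Pi_m$, and it preserves (\ref{majo}) with constants depending on $m$.
\end{proof}

\section{Resurgence and summation}\label{sect5}

We take $\gamma\in(\beta,1)$ in the definition of $\Omega_\theta$, and set $X=\re(e^{i\theta}\eta)$. Moderate functions are then $e^{o(X)}$ on $\Omega_\theta$. For a series $g=\sum c_ku^ke^{-\eta p_k}$ we set
$$
\|g\|_\eta=\sum_k|c_k|\,|e^{-\eta p_k}|\,e^{\e X|k|}.
$$
This is a Banach algebra norm. For vectors we take the maximum over the components.

\begin{proposition}\label{propsum}
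Let $\e$ be small enough. For each sector $\Sigma_m$ meeting $\{|\arg\eta+\theta|<\pi/2\}$, there are a series $g_m$, with the same homogeneity as $\psi_m$ and with exponents in $\Lambda$, and moderate data $v^m$, such that
$$
u^m=v^m+g_m(v^m,\eta)\quad\text{on }\Sigma_m\cap\Omega_\theta .
$$
We have $\|g_m\|_\eta=\ord(e^{-cX})$ on $\Sigma_m$ for $X$ large. For every invariant polynomial $f$, the functions $f(v^m)$ glue together into a holomorphic function $\cS f$ on $\Omega_\theta$.
\end{proposition}

\begin{proof}
Split each series as $r=r^++r^-$, where $r^+$ contains the terms with $\im(e^{-i\theta}p)\le0$. On a line $X={\rm const}$, the norm $\|r^+\|_\eta$ is non-increasing in $\arg\eta$, and $\|r^-\|_\eta$ is non-decreasing. Let $\eta_l$ be the points where this line meets the rays $\phi_l$. We solve the finite system
\begin{equation}\label{fact}
g_m=\sum_{l\le m}r_l^+-\sum_{l>m}r_l^-,\qquad r_l=\psi_l(u+g_{l-1}(u,\eta),\eta),
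\end{equation}
for the series $r_l$, in the norm $\sum_l\|r_l\|_{\eta_l}$. By monotonicity, this norm bounds $\|g_m\|_\eta$ at every point of the line that lies in $\Sigma_m$.

If $\|g\|_\eta\le e^{-\e X}/2$, the components of $u+g$ and the inverses of its components $\tau$ have norm at most $2e^{\e X}$. So, by (\ref{majo}), the right-hand side of (\ref{fact}) maps the ball of radius $e^{-\e X}/2$ holomorphically into a ball of radius $\ord(e^{-cX})$. For $\e<c$ and $X$ large, it is a contraction on half of the first ball. The iterates starting from $0$ do not depend on $X$, and hence neither does the fixed point. This gives the bound on $g_m$.

By contraction again, $u\mapsto u+g_m(u,\eta)$ is injective on moderate data, and $u^m$ has a moderate preimage $v^m$. By (\ref{fact}),
$$
{\rm id}+g_m=({\rm id}+\psi_m)\circ({\rm id}+g_{m-1}).
$$
So (\ref{change}) and equivariance give $v^m=d_m\cdot v^{m-1}$ on the ray $\phi_m$. Thus $f(v^m)$ is continuous across the rays, and it is holomorphic by Morera's theorem.
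\end{proof}

A {\it symbol} $f$ consists of moderate holomorphic functions $f^m$ near all the sectors $\Sigma_m$, together with a moderate holomorphic function $\cS f$ on $\Omega_\theta$. It may depend continuously on parameters in a compact set, and then all estimates are uniform.

An invariant polynomial $f$ defines a symbol, with $f^m=f(u^m)$. So does a power of $\eta$, with all components equal to this power. We let $\cF$ be the smallest class that contains these symbols and is stable under the following operations: linear combinations with continuous coefficients, products, integration in a parameter, and inversion of a symbol whose components $f^m$ all have moderate inverses. By Cauchy's formula, $\cF$ is also stable under $\partial_\rho$.

\begin{lemma}\label{lemexp}
Let $f\in\cF$ and $M>0$. For $\{l,l'\}=\{m-1,m\}$, we have
\begin{equation}\label{R}
f^l=f^{l'}+\sum_{q\in\Pi_m}e^{-\eta q}f_q^{l'}+\ord(e^{-M|\eta|})\qquad(\arg\eta=\phi_m),
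\end{equation}
where the sum is finite and $f_q\in\cF$. Moreover,
\begin{equation}\label{S}
f^m=\cS f+\sum_pe^{-\eta p}\mu_p(\eta)+\ord(e^{-MX})\qquad\text{on }\Sigma_m\cap\Omega_\theta .
\end{equation}
Here the sum is finite, the $\mu_p$'s are moderate and holomorphic, and each $p\in\Lambda$ satisfies $\re(\eta p)\ge cX$ on $\Sigma_m\cap\{X>0\}$.
\end{lemma}

\begin{proof}
On moderate data, the terms with $|k|>n$ contribute $\ord(e^{-\e n|\eta|/2})$ to $\psi_m$, and $\ord(e^{-\e nX/2})$ to $g_m$. The bound on $\|g_m\|_\eta$ gives the inequality on the exponents. For a polynomial $f$, both formulas then follow from Taylor's formula. They are preserved by sums, products and integrals. For an inverse we use a finite geometric series. Note that (\ref{S}) shows that $1/\cS f$ is moderate whenever the $1/f^m$ are.
\end{proof}

\begin{proposition}\label{propres}
If $f\in\cF$, then $\cS f\in\cR_\theta$, and $\cS f-f^0$ is small for $\eta>0$.
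\end{proposition}

\begin{proof}
The last assertion follows from (\ref{S}).

{\it Continuation across the ray.} For this part we rotate the variables so that $\theta=0$. For $\im t>0$, the function $b_{\cS f}(t)$ is an integral along the upper boundary of $\Omega_0$, up to an entire function. We insert (\ref{S}) for the sector that contains this boundary, and treat the three parts separately.

For $f^m$, the path can be turned slightly beyond the vertical. This continues the integral across $(0,\infty)$. The exponents $p$ satisfy $\im p\le0$ and $p\ne0$, and hence $\im p<0$ by the choice of $\theta$. Since $\re\eta=o(|\eta|)$ on the path, their integrals converge for $\im t>\im p$. For the remainder, we turn the path to a ray of the same sector with $\arg\eta<\pi/2$. The integral then converges near $(0,M)$. Since $M$ is arbitrary, $b_{\cS f}$ continues across $(0,\infty)$ from above. The other side is symmetric.

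{\it Endless continuation.} By a {\it term} with base $p$ we mean an integral
$$
\int_{Re^{i\phi}}^{\infty e^{i\phi}}e^{\eta(t-p)}f^m(\eta)\frac{d\eta}\eta,\qquad f\in\cF,\quad\phi_m\le\phi\le\phi_{m+1}.
$$
It is holomorphic in the half-plane where its {\it margin} $\re(e^{i\phi}(p-t))$ is positive. Fix a point $t$, and vary $\phi$ while keeping the margin positive. Inside a sector, the term changes by an entire function. When $\phi$ crosses $\phi_m$, formula (\ref{R}) replaces it by the sum of three parts:
\begin{itemize}
\item the same term in the adjacent sector;
\item finitely many new terms, with bases $p+q$ and margins larger by $w_m(q)$;
\item a function holomorphic in the disc of radius $M$ around $t$.
\end{itemize}

Let $\Lambda_L$ be the set of the sums $q_1+\dots+q_n$, $n\ge0$, with $q_i\in\Pi_{m_i}$ and $\sum w_{m_i}(q_i)\le L$. It is finite, and it is empty for $L<0$. We claim that a term with base $p$ and margin $\mu>0$ at $t_0$ continues along every polygonal path from $t_0$ that avoids $p+\Lambda_L$ and has length less than $\mu+L$.

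If $L<0$, the path stays in the half-plane. The numbers $w_m(q)$ are bounded below by some $c>0$, so we may assume the claim for all values up to $L-c$. Let $t(\varsigma)$ be the path, parametrized by length, and take $M$ larger than its length. We first turn $\phi$ to $-\arg(p-t_0)$, which increases the margin. We then keep $\phi=-\arg(p-t(\varsigma))$ along the path. The margin is $|p-t(\varsigma)|$, which is positive and at least $\mu-\varsigma$.

The argument is monotone on each segment, so only finitely many rays $\phi_m$ are crossed. A term created at time $\varsigma$, with base $p+q$, has margin at least $\mu-\varsigma+w_m(q)$. The rest of the path has length less than $\mu-\varsigma+L$, and it avoids
$$
p+q+\Lambda_{L-w_m(q)}\subset p+\Lambda_L .
$$
So the induction hypothesis applies to this term, and the claim follows.

Finally, $b_{f^0}$ is a term with base $0$, and $b_{\cS f}-b_{f^0}$ is holomorphic near $0$. Near $0$, the jump of $b_{\cS f}$ is therefore the difference of the continuations of $b_{f^0}$ along two short paths. By the claim, it continues endlessly.
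\end{proof}

\section{Estimates at the real turning points}\label{sect6}

In this section $\sigma=1$ and (A3) holds. Let $a$ be a real turning point. If $a$ is a well, we let $H_a$ be the diagonal matrix with entries $\eta^{\mp\rho/4\omega}$ on the sheets $\pm S'$, and $1$ on the others. Otherwise $H_a=I$.

\begin{proposition}\label{propreal}
The frames of Proposition \ref{propframes} on the sectors at $a$ can be chosen so that, for each quotient $J$, the matrix $H_a^{-1}J(a)H_a$ converges as $\eta\to\infty$. The limit is block diagonal with respect to the channels. Its $j$-th block is the identity if $V_j(a)\ne E_0$. It is a connection matrix of the Airy equation if $a$ is a simple zero of $V_j-E_0$, and of the Weber equation $y''=(z^2-\rho/\omega)y$ if $a$ is a well of $V_j$.
\end{proposition}

\begin{proof}
As in \cite{FMW1}, we treat the interaction as a perturbation of scalar equations. We take $Z(a)=0$. Suppose that $V_j-E_0$ vanishes at $a$ to order $k\in\{1,2\}$. Choose a local coordinate $\zeta$ with $\zeta^k\zeta'^2=V_j-E_0$, and multiply $(u_j,hu_j')$ by $\operatorname{diag}(\zeta'^{1/2},\zeta'^{-1/2})$. Up to bounded terms, the $j$-th block of (\ref{sys}) becomes the system associated with
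$$
y''=(z^k-\nu)y,\qquad z=\eta^{2/(k+2)}\zeta .
$$
Here $\nu=0$ if $k=1$. If $k=2$, then $\nu=\rho/\omega$, and the lower left entry of the bounded terms is $\ord(\zeta)$.

On a narrow sector, this equation has two solutions
$$
y_\pm\sim z^{-\frac k4\mp\frac\nu2}\exp\Big(\pm\frac2{k+2}z^{\frac{k+2}2}\Big).
$$
We multiply them by $\eta^{k/(2k+4)}$, and write the resulting fundamental matrix as $Qe^\Phi$. Here
$$
\Phi_\pm=\eta Z_\pm\mp\frac\nu2\log(z+z_0),
$$
with $z_0\ne0$ fixed in the sector. Then $\det Q$ is a non-zero constant, and $Q$ converges for $x\ne a$. The two rows of $Q$ are $\ord\big((|\zeta|+|\eta|^{-2/(k+2)})^{\mp k/4}\big)$. In the other channels we let $Q$ be the eigenbasis and $\Phi=\eta Z$.

In the basis $Q$, the matrix of the full system in the variable $x$ is $\Phi'+\ord(|x-a|^{-1/2})$. We solve (\ref{lev}) with this remainder on the whole half-strip, integrating the diagonal entries from $a$. The exponential in (\ref{lev}) remains bounded. Indeed, the logarithms have $w$-derivative $\ord(\min(|z|,1))$, while $|\eta\dot Z_\alpha|\ge c|z|^2$ for the pairs in which they occur. So the iteration converges if $r$ is small.

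By dominated convergence, the off-diagonal entries of $g$ tend to $0$ as $\eta\to\infty$. Its diagonal entries have non-zero limits, and $g(a)\to I$. The frames $G=Qge^{\Phi-\eta Z}H_a^{-1}$ then have all the required properties.
\end{proof}

\section{Quantization condition}\label{sect7}

We work in $\Sigma_0$, with $\eta>0$. Let $\Delta_+$ be the unbounded triangle just above $\R_+$, and $\Delta_-$ the one just below $\R_-$. Along the non-real ray of $\Delta_\pm$, exactly $N$ columns of $G_{\Delta_\pm}e^{\eta Z}$ decay, and the others grow. The normalization only adds to a column multiples of columns that are smaller along this ray. So it preserves the space of outgoing solutions.

Let $x_1<\dots<x_n$ be the real vertices. We go from $\Delta_-$ to $\Delta_+$ through the triangles that touch $\R$ from above. The transfer matrix between the two frames is
\begin{equation}\label{transfer}
M_n\,e^{\eta(Z(x_n)-Z(x_{n-1}))}\,M_{n-1}\cdots e^{\eta(Z(x_2)-Z(x_1))}\,M_1,
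\end{equation}
where $M_l$ is a product of matrices $J_e(x_l)^{\pm1}$. Let $\W$ be its minor whose columns are the sheets decaying in $\Delta_-$, and whose rows are the sheets growing in $\Delta_+$. Up to a non-vanishing factor, $\W$ is the Wronskian of the outgoing solutions. It is not changed by the normalization of the frames.

\begin{proof}[Proof of Theorem \ref{thQ}]
By Proposition \ref{propnormal} (a), $\W$ is a holomorphic function of the data on $\{|\tau^{\pm1}|,|s|<e^{\e\eta}\}$, bounded by $e^{C\eta}$. As in the proof of Proposition \ref{propchange}, it is a series of invariant monomials, with exponents in a single coset of $\Lambda$. Substituting $u^0=v^0+g_0(v^0,\eta)$, we get
$$
\W=\sum_kc_k(v^0)^ke^{-\eta p_k},\qquad\sum_k|c_k|e^{\e\eta|k|-\eta\re p_k}\le e^{C\eta}\quad(\eta\ge\eta_1),
$$
with a smaller $\e$. Hence $\e|k|\le\re p_k+C$ when $c_k\ne0$. We divide by $e^{-\eta p}$, for an exponent $p$ of minimal real part. The exponents then form a discrete set.

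Collecting equal exponents gives (\ref{quant}), with $F_p=\cS f_p$ and $f_p$ an invariant polynomial. By Proposition \ref{propres}, $F_p\in\cR_\theta$. Finally, $|(v^0)^k|\le\exp(C'\eta^\beta(1+\re p_k))$. Together with the above bound at $\eta=\eta_1$, this gives (\ref{conv}).
\end{proof}

From now on $\sigma=1$. We set $\cN=\prod_{\rm wells}\eta^{-\rho/2\omega}$.

\begin{proposition}\label{proplead}
Under (A3), we can normalize (\ref{quant}) so that the symbol
$$
f_\chi=\cN^{-1}\sum_{p\in\Pi\cap i\R}\chi(ip)f_p
$$
satisfies $f_\chi^m\to c(\rho)\cD(\rho,\chi)$ as $\eta\to\infty$ in $\Sigma_m$, for every $m\in\Z$. The convergence is uniform in $\chi\in\T$ and $\rho$, and $c(\rho)$ does not vanish.
\end{proposition}

\begin{proof}
We expand the minor of (\ref{transfer}) by the Cauchy--Binet formula. This gives a sum over the choices of $N$ sheets on each real edge. On such an edge, each $\re\xi_i$ is positive, negative or identically zero. Call a choice {\it dominant} if on every edge it contains all the positive sheets and no negative one. The dominant choices have exponentials of the same modulus, and the other choices have exponentially smaller ones.

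Up to small errors, $M_l$ is diagonal at a regular vertex, and it is a polynomial in the data at a turning point. This holds uniformly for $\e$-bounded data. Also, $g_0$ has only exponents with positive real part. So, after dividing by one of the dominant exponentials, we have $\re p\ge0$ for all exponents. The $f_p$'s with $p\in i\R$ are sums, over dominant choices, of products of minors of these polynomial matrices. They involve only the $\tau$'s, and the $s$'s of the real turning points.

Conjugate the data at each well by $H_a$. By Propositions \ref{propframes}, \ref{propreal} and \ref{propnormal} (b), the variables just mentioned then converge in every sector. Here we use that $\Theta$ and the changes of coordinates of Proposition \ref{propchange} commute with this conjugation.

A dominant choice contains the sheet $-S'$, but not $+S'$, to the left of a well. It contains $+S'$, but not $-S'$, to the right. Hence the conjugation divides each $f_p$, $p\in i\R$, by $\cN$. So $f_p^m/\cN$ has a limit $c_p(\rho)$ in $\Sigma_m$. By (\ref{R}), the limit does not depend on $m$.

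To compute it, we take $\eta>0$ and use the frames before normalization. The limits of the $M_l$, conjugated at the wells, are block diagonal. The minor therefore factorizes over the channels. Each factor is given by the classical matching of leading-order WKB solutions with Airy and Weber functions (see \cite{Fe}). Up to non-vanishing functions of $\rho$ and exponentials $e^{\eta\cdot{\rm const}}$, the contributions are as follows:
\begin{itemize}
\item a well gives $\eta^{-\rho/2\omega}/\Gamma(\frac12-\frac\rho{2\omega})$;
\item a bounded allowed interval $I$ gives $\cos(\eta\cA_I(E_0)+\rho\cA_I'(E_0))$;
\item an unbounded allowed interval gives $1$.
\end{itemize}
With a suitable choice of the dominant exponential, we thus have
$$
\sum_{p\in\Pi\cap i\R}e^{-\eta p}c_p(\rho)=c(\rho)\cD(\rho,\chi_h)+o(1).
$$
Two trigonometric polynomials in $\eta$ whose difference tends to $0$ have the same coefficients. The result follows.
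\end{proof}

\section{Completion of the proof}\label{sect8}

\subsection{The Rayleigh--Schr\"odinger series}
We prove Theorem \ref{thRS}. Assumption (A3) is not used here. We use the Ramis--Sibuya theorem \cite{Lo2}: bounded holomorphic functions on sectors covering a neighbourhood of infinity, with small differences, have a common Gevrey-1 expansion.

Let $\widehat G$ be a formal WKB frame away from $T$. If $G$ is a frame bounded on an open set, then $G=\widehat G\,d+\ord(h^\infty)$ inside this set, with $d$ diagonal and independent of $x$. Indeed, truncating $\widehat G$ at a high order, we see that $M=\widehat G^{-1}G$ is bounded and satisfies $M'=\eta[Z',M]+\ord(h^k)$. Repeated use of Cauchy's inequalities then gives $M_\alpha=\ord(h^k)$, and clearly $M_{ii}'=\ord(h^k)$.

The sheet $-S'$ is single-valued around the well. Let $f$ be the product of its entries $\tau^{-1}$ over the edges at $x_0$. This is an invariant monomial, and the family $(f^m)$ is periodic. By the preceding paragraph, $f^m$ is asymptotic to the multiplier $\widehat f(\rho,h)$, around $x_0$, of the formal WKB solution on this sheet. The first transport equation gives
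$$
\widehat f(\rho,0)=e^{i\pi(\rho/\omega-1)}.
$$
So $f^m-1$ is bounded away from $0$ on a small circle around $(2n+1)\omega$, and it has one zero $\varrho^m(\eta)$ inside. These zeros are the components of the symbol
$$
\varrho=\frac1{2\pi i}\oint\frac{\rho\,\partial_\rho f}{f-1}\,d\rho\ \in\ \cF .
$$
They are bounded and periodic, and their differences are small. So they have a common Gevrey-1 expansion. It is the unique formal solution of $\widehat f(\rho,h)=1$ that starts with $(2n+1)\omega$. The formal eigenfunction is single-valued, so this solution is $e(h)$. By Proposition \ref{propres}, $\cS\varrho\in\cR_\theta$ has the same expansion. Uniqueness follows from Lemma \ref{lemapp}. \qed

\subsection{The resonances}
We prove Theorem \ref{thmain}. By Proposition \ref{proplead}, the symbol $f_\chi$ is invertible in $\cF$ for $(\rho,\chi)\in\cC\times\T_0$. For $\chi=\chi_h$ we have
$$
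\W=\cN\,\cS f_\chi\,(1+\mathcal V),\qquad\mathcal V=\sum_{\re p>0}e^{-\eta p}\,\cS\Big(\frac{f_p}{\cN f_\chi}\Big).
$$
The real parts of these exponents are bounded away from $0$. So, by (\ref{conv}), the sum of the moduli of the coefficients of $\mathcal V$, with weights $e^{-K\eta^\beta\re p}$, is as close to $0$ as we wish if $K$ is large. Rouch\'e's theorem gives the number of resonances. The residue theorem gives
$$
\sum_j\rho_j^l=\frac1{2\pi i}\oint_\cC\rho^l\,\cS\Big(\frac{\partial_\rho f_\chi}{f_\chi}\Big)d\rho-\frac l{2\pi i}\oint_\cC\rho^{l-1}\log(1+\mathcal V)\,d\rho .
$$
The first integral is $a_{l,0}$. In the second one we expand the logarithm and collect equal exponents. Each exponent receives finitely many contributions, so its coefficient $a_{l,p}$ is of the form $\cS f$ with $f\in\cF$. It therefore belongs to $\cR_\theta$. The weights are multiplicative, and this gives (\ref{trans}) with the stated bound.

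It remains to identify $a_{1,0}$ in the case of a well $x_0$. We first construct an exact solution localized at $x_0$. Take $\rho=\varrho^m(\eta)$, and consider on $|x-x_0|=r$ the columns of the local frames that correspond to $-S'$. We normalize them at one point, and match them from triangle to triangle by the diagonal entries of the $J_e$. They are bounded, and by Proposition \ref{propframes} (1) their differences between adjacent sectors are small. So their expansion, which is the amplitude of the formal eigenfunction, is Gevrey-1 uniformly on the circle. By the maximum principle, the same holds in the disc.

Truncating this amplitude at order $\delta\eta$ solves the equation up to a small relative error. By Gronwall's lemma on a sufficiently small disc around $x_0$, we obtain an exact solution of (\ref{sys}) for $\eta>0$ and $\rho=\varrho^0(\eta)$, of the form
$$
Y=e^{-\eta S}(Y_0(x)+o(1)),\qquad Y_0\not\equiv0 .
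$$

Write $Y=Ge^{\eta(Z-Z(x_0))}c_\mp$ in the local frames along the real edges to the left and to the right of $x_0$. The vector $c_-$ is bounded away from $0$. We use the bound $Y=\ord(|e^{-\eta S}|)$ at points near these edges. It shows that the components of $c_-$ on the non-positive sheets are small, and so are those of $c_+$ on the non-negative sheets.

Up to a small error, the normalization multiplies $c_\mp$ by moderate unipotent matrices supported on descending pairs. This preserves both properties, and $1/|c_-|$ stays moderate. Since $M_lc_-=c_+$ at $x_l=x_0$, Cramer's rule shows that every minor of $M_l$ occurring in a dominant choice is small.

Hence $f_\chi^0$ is small at $\rho=\varrho^0(\eta)$, for all $\chi$. The zero of $\cD$ is simple, so $a_{1,0}-\cS\varrho$ is small for $\eta>0$. By Lemma \ref{lemapp}, $a_{1,0}=\cS\varrho$. \qed

\subsection{Proof of Remark \ref{remclass}}\label{sectrem}
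Suppose that $\Lambda\subset\R$ and $\theta\in(0,\pi/2)$. Let $\Sigma_m$ contain the direction $-\pi/2$. No real $p$ satisfies $\re(\eta p)>0$ in this direction, so $g_m=0$. Thus $\cS f=f^m$ near this direction, for every $f\in\cF$ and every such $\theta$. The sums are therefore continuations of one another, and they are moderate on closed subsectors of $-\pi<\arg\eta<\pi/2$. By (\ref{major}), their Borel transforms grow at most exponentially on the rays $0<\arg t<\pi/2$. Negative $\theta$ is treated in the same way.

Now let $N=1$, $V$ be even, and $V(0)>E_0$. We take $0$ as a vertex, and as the point $x_\Delta$ of an adjacent triangle. We add the entries of $G_\Delta(0)$ to the data. Normalization multiplies them by $K_\Delta(0)$, which is $I$ up to a small error. So Proposition \ref{propchange} still holds, provided that $0$ is added to $T$ in the definition of $\Lambda$.

We replace $\W$ by $u(0)$ or by $hu'(0)$, where $u$ is the solution outgoing at $-\infty$. Then (\ref{transfer}) stops at $0$ and is multiplied by $G_\Delta(0)$, whose entries have non-zero limits. The proof of Theorem \ref{thmain} now applies, with $\cD$ containing only the factors of the negative half-line. \qed

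\section{Appendix}

\begin{lemma}\label{lemapp}
Let $F\in\cR_\theta$. If $F$ is small for $\eta>0$, then $F=0$. If $F$ has the Gevrey-1 expansion $\sum f_kh^k$ for $\eta>0$, then $\cB F=\sum f_kt^k/k!$ near $0$. In that case, for every $M$,
\begin{equation}\label{trunc}
F(\eta)=\eta\int_0^{Me^{i\theta}}e^{-\eta t}\,\cB F(t)\,dt+\ord(|\eta|e^{-M|\eta|})\qquad(\arg\eta=-\theta).
\end{equation}
If the integral up to infinity converges absolutely for large $\eta$, then it gives $F$.
\end{lemma}

\begin{proof}
If $F$ is small for $\eta>0$, then $b_F$ is holomorphic near $0$. So $\cB F=0$. In the Gevrey case, $F$ differs by a small function from $\eta\int_0^\delta e^{-\eta t'}\varphi(t')dt'$, where $\varphi(t)=\sum f_kt^k/k!$. Near $0$, and up to a holomorphic function, $b_F$ then equals
$$
\int_0^\delta\frac{\varphi(t')e^{\eta_0(t-t')}}{t'-t}\,dt' .
$$
This has a logarithmic singularity at $0$, with jump $2\pi i\varphi$. So $\cB F=\varphi$.

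We now rotate so that $\theta=0$. By Laplace inversion,
$$
F(\eta)=\frac\eta{2\pi i}\int e^{-\eta t}b_F(t)\,dt .
$$
The path can be bent into two half-lines of slopes $\pm1$, on which $b_F$ grows at most exponentially. Moving their common vertex from $-1$ to $M$ gives (\ref{trunc}).

For the two remaining assertions, it is enough to show the following. A holomorphic function on $\Omega_0$ vanishes if it is $\ord(\exp|\eta|^\gamma)$ there, and $\ord(e^{-M\eta})$ on the positive axis for every $M$. Take $\gamma<\gamma'<1$. Composing with $\zeta\mapsto\zeta+\zeta^{\gamma'}$ and multiplying by $\exp(-\zeta^{\gamma'})$, we get a bounded function $\widetilde F$ on a half-plane $\re\zeta\ge R'$, with the same decay on the axis. We apply the Phragm\'en--Lindel\"of principle in the two quadrants, and then in the half-plane. It gives $|e^{M(\zeta-R')}\widetilde F(\zeta)|\le\sup|\widetilde F|$ for every $M$. Hence $\widetilde F=0$.
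\end{proof}

\end{document}
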